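\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\tS}{\widetilde{\Sigma}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\Symp}{\mathrm{Symp}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title[Homotopy groups of the space of symplectic forms]
{Infinite rank homotopy groups of the space of symplectic forms on ruled surfaces}
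\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that, on an irrational ruled surface, every homotopy group of every component of the space of cohomologous symplectic forms surjects onto a free abelian group of infinite rank. This extends to all degrees a theorem of Lin and Wu on the set of components. We also obtain infinite rank in all positive degrees for any closed symplectic four-manifold with infinite fundamental group that has been blown up at least twice.
\end{abstract}

\maketitle

\section{Introduction}

The uniqueness problem for symplectic structures has a version with parameters. Instead of asking whether two symplectic forms can be joined by a path, one asks whether a sphere of symplectic forms can be filled by a ball. Background on both versions can be found in \cite{Salamon} and \cite[Chapter 13]{MS}.

Let $X$ be a closed connected $4$-manifold and let $\cS$ be the space of all symplectic forms on $X$, with the $C^\infty$ topology. For $a\in H^2(X;\RR)$, put
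\[
\cS_a:=\{\omega\in\cS \mid [\omega]=a\}.
\]
By an \emph{irrational ruled surface} we mean an oriented $S^2$-bundle over a closed oriented surface of positive genus. Lin and Wu \cite{LW} proved that for such $X$ the space $\cS_a$ has infinitely many components whenever it is nonempty; see also Lin--Wu--Xie--Zhang \cite{LWXZ}. Their theorem does not describe the components themselves.

\begin{question}\label{question}
Let $X$ be an irrational ruled surface. For which $k\geq 1$ is the group $\pi_k(\cS_a,\omega)$ finitely generated?
\end{question}

For the space $\mathcal N$ of nondegenerate $2$-forms, the answer is ``for all $k$'', by obstruction theory. Essential spheres of symplectic forms on $4$-manifolds have come from two sources. Kronheimer \cite{Kronheimer} detected spheres of odd dimension on certain algebraic surfaces by family Seiberg--Witten invariants, and Smirnov \cite{Smirnov} and Lin \cite{Lin} used these invariants to detect loops on many other manifolds. The second source is the diffeomorphism group of $S^1\times D^3$, used by Wang \cite{Wang} for forms that are standard near the boundary. Recently Lou and Zhang \cite{LZ} showed, using the translations of the torus, that all homotopy groups of $\Diff_\partial(S^1\times D^3)$ inject into those of $\cS_a$ for $X=T^4$. In particular, $\cS_a$ has infinitely many components in that case too.

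Our main result is that the answer to Question \ref{question} is ``for no $k$''. We write $\ZZ^\infty=\bigoplus_{m\geq1}\ZZ$, and we map $\Diff(X)$ to $\cS$ by $f\mapsto f_*\omega$.

\begin{theorem}\label{thm: main}
Let $\omega$ be any symplectic form on an irrational ruled surface $X$, and let $a=[\omega]$. For every $k\geq1$ there is a homomorphism $\delta$ such that the composition
\[
\pi_k(\Diff(X),\id)\longrightarrow\pi_k(\cS_a,\omega)\longrightarrow\pi_k(\cS,\omega)\overset{\delta}{\longrightarrow}\ZZ^\infty
\]
has image of infinite rank. Hence each of these three homotopy groups surjects onto $\ZZ^\infty$. For $k=0$ there is a locally constant function $\delta:\cS\to\ZZ^\infty$ which takes infinitely many values on $\cS_a$.
\end{theorem}

The case $k=0$ gives the theorem of Lin and Wu, which is not used in our proof.

\begin{corollary}\label{cor: main}
In the setting of Theorem \ref{thm: main}, the following hold for every $k\geq1$.
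\begin{enumerate}
\item Every component of $\cS_a$, and every component of $\cS$, has infinite $k$-th Betti number.
\item The kernel of $\pi_k(\cS_a,\omega)\to\pi_k(\mathcal N,\omega)$ surjects onto $\ZZ^\infty$, and so does its image in $\pi_k(\cS,\omega)$. Thus the parametric $h$-principle fails in every degree.
\item The cokernel of $\pi_k(\Symp(X,\omega))\to\pi_k(\Diff(X))$ surjects onto $\ZZ^\infty$.
\end{enumerate}
\end{corollary}

For manifolds that have been blown up twice, a more elementary argument gives infinite rank without any ruling.

\begin{theorem}\label{thm: blowup}
Let $(X,\omega)$ be a closed connected symplectic $4$-manifold with infinite fundamental group, and let $a=[\omega]$. Suppose that $X$ contains two disjoint symplectic spheres of square $-1$. Then $\pi_k(\cS_a,\omega)$ contains a subgroup isomorphic to $\ZZ^\infty$ for every $k\geq1$.
\end{theorem}

\begin{remark}
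The assertion about $\Diff(X)$ in Theorem \ref{thm: main} is the higher degree counterpart of the results on the mapping class groups of ruled surfaces in \cite{LWXZ,Guo,You}. Theorem \ref{thm: blowup} applies to all blow-ups of irrational ruled surfaces at two or more points. By Gompf \cite{Gompf}, it also gives examples with any infinite finitely presented fundamental group. We do not treat one-point blow-ups. Nor do we decide whether $\cS_a$ can be disconnected for a non-minimal or a simply connected closed $4$-manifold.
\end{remark}

The proof of Theorem \ref{thm: main} follows the plan of \cite{LW}: a symplectic form determines a ruling, and a barbell diffeomorphism moves a section of the ruling in a way that is detected by double points, as in the work of Dax \cite{Dax}, Gabai \cite{Gabai} and Lin--Wu--Xie--Zhang \cite{LWXZ}. Two new ingredients are needed. The first is a double point invariant for families of any dimension. It is defined on the universal cover, and it weighs the double points by cohomology classes of $\Omega S^2$. The second is a $k$-parameter version of the barbell diffeomorphism of Budney and Gabai \cite{BG}, with three cuffs. It is built from an iterated Whitehead product, in the spirit of the families of Watanabe \cite{Watanabe} and Kosanovi\'c \cite{Kosanovic}. Its invariant is $k+1$ modulo $2$, which settles the even degrees. For the odd degrees we rotate these families around a curve in the base.

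\section{Some invariants of families of symplectic forms}\label{sec: invariants}

We need one result from symplectic geometry.

\begin{theorem}[\cite{McDuffRuled,LiLiu,LM}]\label{thm: ruling}
Let $\omega$ be a symplectic form on an irrational ruled surface $X$, and let $J$ be an $\omega$-tame almost complex structure. Then the embedded $J$-holomorphic spheres in $X$ are the fibers of a smooth $S^2$-bundle $X\to\Sigma_J$. If $(\omega,J)$ depends smoothly on a parameter, so does this bundle.
\end{theorem}

No genericity is required of $J$: the fiber class generates $\pi_2(X)$, so there is no bubbling, and the spheres are automatically regular.

For the rest of this section $X=S^2\times\Sigma$, where $\Sigma$ has positive genus. Let $\Gamma=\pi_1(\Sigma)$ act on the universal covers $\tS$ and $\tX=S^2\times\tS$. Fix a point $q\in S^2$, a metric of nonpositive curvature on $\Sigma$, and a class $\alpha\in H^1(\Sigma;\ZZ)=\mathrm{Hom}(\Gamma,\ZZ)$. Let $s:\tS\to\tX$ be the section $s(x)=(q,x)$. We use the same letter for the induced section of $X$. Any two points $x,y\in\tS$ are joined by a unique geodesic segment $[x,y]$.

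Let $\{\omega_b\}_{b\in B}$ be a smooth family of symplectic forms on $X$, parametrized by a compact manifold $B$. A \emph{marking} of this family consists of smooth families of
\begin{enumerate}
\item $\omega_b$-tame almost complex structures $J_b$;
\item $\Gamma$-equivariant submersions $p_b:\tX\to\tS$ whose fibers are the lifts of the embedded $J_b$-holomorphic spheres;
\item $\Gamma$-equivariant maps $e_{b,\tau}:\tS\to\tX$, for $\tau\in[0,1]$, with $e_{b,0}=s$ and $p_b\circ e_{b,1}=\id$.
\end{enumerate}

\begin{lemma}\label{lem: marking}
Every marking given over $\partial B$ extends over $B$. In particular, markings exist when $B$ is closed.
\end{lemma}

\begin{proof}
The family $J_b$ extends because the space of almost complex structures tamed by a given form is contractible.

By Theorem \ref{thm: ruling}, the lifted $J_b$-spheres are parametrized by the universal cover of the closed surface $\Sigma_{J_b}$, whose fundamental group is $\Gamma$. A choice of $p_b$ is an equivariant diffeomorphism from this cover to $\tS$. Such diffeomorphisms exist by Nielsen's theorem, so the choices form a principal bundle over $B$ for the group of equivariant diffeomorphisms of $\tS$. This group is $\Diff_0(\Sigma)$ in genus at least two, and the universal cover of $\Diff_0(\Sigma)$ in genus one. In both cases it is contractible \cite{EE}. So $p_b$ extends.

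For $b\in\partial B$, the maps $p_b\circ e_{b,\tau}$ form a path from $p_b\circ s$ to $\id$ in the space of equivariant maps $\tS\to\tS$. This space is contractible by geodesic interpolation, so the family of paths extends over $B$. Now apply the homotopy lifting property of the $S^2$-bundle $B\times X\to B\times\Sigma$ given by $p_b$, starting from $s$ and working relative to $\partial B$. Lifting the result to the universal covers gives $e_{b,\tau}$.
\end{proof}

Call a smooth family of equivariant maps $e=\{e_{b,\tau}\}$ an \emph{admissible homotopy} over $B$ if $e_{b,0}=s$ and $e_{b,1}$ is injective for every $b$. The third part of a marking is admissible. We will count those double points $e_{b,\tau}(x)=e_{b,\tau}(y)$ for which the segment $[x,y]$ passes through a translate of $x$. For $m\geq1$, let
\[
W_m=\{(g,x,y)\in\Gamma\times\tS\times\tS\mid \alpha(g)=m,\ gx\in[x,y]\}/\Gamma,
\]
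where $h\cdot(g,x,y)=(hgh^{-1},hx,hy)$. Before taking the quotient, each $g$ contributes a copy of $\tS\times[0,\infty)$, with coordinates $x$ and $d(gx,y)$. So $W_m$ is an oriented $3$-manifold with boundary $\{y=gx\}$. For an admissible homotopy $e$, let $Z_m(e)$ be the preimage of the diagonal under
\begin{equation}\label{eq: ev}
B\times[0,1]\times W_m\to(\tX\times\tX)/\Gamma,\qquad (b,\tau,[g,x,y])\mapsto[e_{b,\tau}(x),e_{b,\tau}(y)].
\end{equation}

\begin{lemma}\label{lem: compact}
The set $Z_m(e)$ is compact, and it is empty for large $m$. It is disjoint from $\{\tau=0\}$, from $\{\tau=1\}$ and from $B\times[0,1]\times\partial W_m$. After a small perturbation of $e$ supported in $0<\tau<1$, the maps \eqref{eq: ev} are transverse to the diagonal.
\end{lemma}

\begin{proof}
By equivariance and compactness, the $\tS$-coordinate of $e_{b,\tau}(x)$ lies within a uniform distance $R$ of $x$. Hence $d(x,gx)\leq d(x,y)\leq2R$ on $Z_m(e)$. We may take $x$ in a compact fundamental domain, and then only finitely many $g$ occur. This proves the first sentence.

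On $W_m$ we have $x\neq y$, so $Z_m(e)$ avoids the values $\tau=0,1$, where $e_{b,\tau}$ is injective. If $h\neq1$, then $e_{b,\tau}(hx)=h\,e_{b,\tau}(x)\neq e_{b,\tau}(x)$. Therefore $x$ and $y$ have different images in $\Sigma$ at every point of $Z_m(e)$. This excludes $\partial W_m$. It also shows that $e$ can be perturbed independently near $x$ and near $y$, which gives transversality.
\end{proof}

Suppose that $B$ is closed, oriented and of dimension $k$. After perturbation, $Z_m(e)$ is a closed oriented manifold of dimension $(k+1)+3-4=k$. It comes with two maps,
\[
\mathrm x:Z_m(e)\to\Sigma\qquad\text{and}\qquad \ell:Z_m(e)\to\Omega S^2 .
\]
The first records the image of $x$. To define the second, let $e'$ be the $S^2$-coordinate of $e$. The paths $\sigma\mapsto e'_{b,\sigma}(x)$ and $\sigma\mapsto e'_{b,\sigma}(y)$, for $0\leq\sigma\leq\tau$, both start at $q$ and have the same end point. The loop $\ell$ is the first path followed by the reverse of the second. Let $\xi_j$ be a generator of $H^j(\Omega S^2;\ZZ)\cong\ZZ$, and define
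\[
\delta_m(e)=\begin{cases}
\langle \ell^*\xi_k,[Z_m(e)]\rangle & \text{if $k$ is even},\\
\langle \mathrm x^*\alpha\cup\ell^*\xi_{k-1},[Z_m(e)]\rangle & \text{if $k$ is odd}.
\end{cases}
\]

\begin{proposition}\label{prop: invariant}
Let $\{\omega_b\}$ be a family of symplectic forms over a closed oriented $k$-manifold $B$, and let $e$ be the homotopy in a marking. Then $\delta=(\delta_m(e))_{m\geq1}\in\ZZ^\infty$ depends only on the oriented bordism class of $B\to\cS$, and it is additive. In particular, it defines a locally constant function on $\cS$ for $k=0$, and a homomorphism $\pi_k(\cS,\omega)\to\ZZ^\infty$ for $k\geq1$.
\end{proposition}

\begin{proof}
Suppose that two marked families are joined by a bordism in $\cS$. We may take the bordism to be smooth, since $\cS$ is open in the space of closed forms. By Lemma \ref{lem: marking} the markings extend over it. Apply Lemma \ref{lem: compact} to the extension, perturbing relative to the boundary. We obtain a compact oriented bordism between the two manifolds $Z_m$, over which $\mathrm x$ and $\ell$ extend. Additivity under disjoint union is clear.
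\end{proof}

\begin{corollary}\label{cor: compute}
Suppose that the spheres $S^2\times\{x\}$ are holomorphic for some $\omega$-tame $J$. Let $\{\tilde f_b\}_{b\in B}$ be equivariant diffeomorphisms of $\tX$, covering diffeomorphisms $f_b$ of $X$. If $e$ is an admissible homotopy with $e_{b,1}=\tilde f_b\circ s$, then the invariant of the family $\{f_{b*}\omega\}$ is $(\delta_m(e))_{m\geq1}$.
\end{corollary}

\begin{proof}
Let $p:\tX\to\tS$ be the projection. Then $(f_{b*}J,\ p\circ\tilde f_b^{-1},\ e)$ is a marking.
\end{proof}

\section{The construction of essential spheres of symplectic forms}\label{sec: construction}

Fix $k\geq0$. We begin with a family of diffeomorphisms in dimension three.

Choose a closed disk $U\subset S^2\setminus\{q\}$. Take a $3$-ball $C$ and two shells $P_i=S^2\times[0,1]$, $i=0,1$. Join $C$ to $P_i$ by a $1$-handle $H_i$ attached inside $\operatorname{int}(U)\times\{0\}$, respecting orientations. The result $M^+$ is a $3$-ball with two holes. Let $M$ be the complement in $M^+$ of the interior of a small ball $D\subset\operatorname{int}(C)$. Thus $M$ has an outer boundary sphere and three inner ones. Number the inner spheres $0,1,2$, the last being $\partial D$. We will use the following objects:
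\begin{itemize}
\item the arcs $c_i(r)=(q,r)\in P_i$ for $i=0,1$, and a radial arc $c_2\subset C$ from the outer boundary to $\partial D$;
\item the cocore disk $L$ of $H_0$;
\item a map $\kappa:S^2\to S^2$ with $\kappa(U)=\{q\}$, homotopic to the identity relative to $q$;
\item the map $h:M\to S^2$ which is the projection followed by $\kappa$ on the two shells, and is constantly $q$ elsewhere.
\end{itemize}

Base $M$ at a point of $C\setminus c_2$ on the outer boundary. The inner spheres give classes $u_0,u_1,u_2\in\pi_2(M)$. Consider the iterated Whitehead product
\[
\mu=[u_1,[u_1,\dots,[u_1,u_0]\dots]]\in\pi_{k+2}(M^+),
\]
in which $u_1$ occurs $k$ times. View $M^+$ as a subset of $\RR^3$, and translate the small ball $D$ along a family of loops, parametrized by $z\in S^{k+1}$, which represents $\mu$. By isotopy extension, this motion is induced by diffeomorphisms $\rho_{z,\sigma}$ of $M^+$, for $\sigma\in[0,1]$, supported in the interior. We arrange that $\rho_{z,\sigma}=\id$ when $\sigma=0$ or $z$ is near the base point, and that $\rho_{z,1}$ is the identity near $D$. Put $\rho_z=\rho_{z,1}|_M$.

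The double point count will reduce to the following count for paths in $M$. Let $\{c_z\}$ be a family of paths with fixed end points outside $c_2\cup L$, parametrized by a closed $(k+1)$-manifold. In general position,
\begin{equation}\label{eq: Y}
\{(z,r,r')\mid r<r',\ c_z(r)\in c_2,\ c_z(r')\in L\}
\end{equation}
is a closed $k$-manifold. It maps to $\Omega S^2$ by $h\circ c_z|_{[r,r']}$. Let $\Xi(\{c_z\})\in\FF_2$ be the value of $\xi_k$ on it.

This number depends only on the mod $2$ homology class of the family in the path space $\mathcal P$. To see this, let $T=\{0\leq r\leq r'\leq1\}$. The Thom classes of $c_2$ and $L$ give a class of degree $3$ on $\mathcal P\times T$, supported on the closed set $\{c(r)\in c_2,\ c(r')\in L\}$. This set misses $\mathcal P\times\partial T$. The pull-back of $\xi_k$ is defined near it, because $h$ is constant near $c_2\cup L$. The product of the two classes, integrated over $T$, is a class in $H^{k+1}(\mathcal P;\FF_2)$ which computes $\Xi$.

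\begin{lemma}\label{lem: count}
We have $\Xi(\{\rho_z\circ c_0\})+\Xi(\{\rho_z\circ c_1\})=k+1$ in $\FF_2$.
\end{lemma}

\begin{proof}
Since $M\simeq S^2\vee S^2\vee S^2$, the Pontryagin ring $H_*(\Omega M;\FF_2)$ is the free associative algebra on three classes of degree one, again denoted by $u_0,u_1,u_2$. The Hurewicz map takes Whitehead products to commutators; see \cite{Whitehead}. Write $\langle\lambda,v\rangle$ for the coefficient of a word $v$ in an element $\lambda$.

Join the base point to $c_i(0)$ by a path $\beta_i$ in the outer boundary. Choose $\beta_0$ and $\beta_1$ disjoint from $c_2$, with $\beta_0$ crossing $L$ once and $\beta_1$ disjoint from $L$. Let $\lambda_i\in H_{k+1}(\Omega M;\FF_2)$ be the class of the sphere of loops
\[
\lambda_i(z)=\beta_i\cdot(\rho_z\circ c_i)\cdot c_i^{-1}\cdot\beta_i^{-1}.
\]
In $M^+$, the homotopy $\rho_{z,\sigma}\circ c_2$ identifies $\lambda_2$ with $\mu$. Therefore
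\begin{equation}\label{eq: lambda2}
\lambda_2=\sum_{j=0}^k\binom kj u_1^{k-j}u_0u_1^{j}+(\text{words containing }u_2).
\end{equation}

We use the analogue of the cyclic symmetry of Milnor invariants to pass from $\lambda_2$ to $\lambda_0$ and $\lambda_1$. Consider the map $S^{k+1}\times\Omega M\to\Omega M$ induced by $\rho$. Since $\rho_z$ fixes the $i$-th inner sphere pointwise, it conjugates the loops representing $u_i$ by $\lambda_i(z)$. Hence $[S^{k+1}]\times u_i$ is sent to $\lambda_iu_i+u_i\lambda_i$. The outer sphere represents $u_0+u_1+u_2$. It contains the base point and is fixed pointwise, so $\sum_i(\lambda_iu_i+u_i\lambda_i)=0$. The coefficient of $u_2vu_i$ in this relation gives
\begin{equation}\label{eq: cyclic}
\langle\lambda_i,u_2v\rangle=\langle\lambda_2,vu_i\rangle\qquad\text{for every word $v$ of length $k$.}
\end{equation}

Now let $i\in\{0,1\}$. The family $\rho_z\circ c_i$ is homotopic to $\beta_i^{-1}\cdot\lambda_i(z)\cdot\beta_i\cdot c_i$, so we can evaluate $\Xi$ on one word of $\lambda_i$ at a time. Represent $u_j$ by a circle of loops which run to a parallel copy of the $j$-th inner sphere, sweep it out once, and return. The circle $u_2$ meets $c_2$ once, transversely, and misses $L$. Each loop of $u_0$ crosses $L$ once going out and once coming back, and misses $c_2$. The circle $u_1$ misses both. A word of length $k+1$ is represented by the corresponding $(k+1)$-torus of concatenated loops.

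For this torus, the manifold \eqref{eq: Y} consists of one $k$-torus for each pair formed by a letter $u_2$ and a later crossing of $L$. The map from this $k$-torus to $\Omega S^2$ is the product of the images under $h$ of the letters swept out in between. The map $h$ kills $u_2$ and sends $u_0$ and $u_1$ to the generator $u$ of $H_*(\Omega S^2;\FF_2)=\FF_2[u]$. If some letter is not swept out in between, the map factors through a smaller torus. So the pair contributes $1$ exactly when the other $k$ letters all lie in between and all differ from $u_2$.

Thus the word must be $u_2v$, with $v$ a word in $u_0,u_1$. The crossing is either the return crossing of the last letter, if $v$ ends in $u_0$, or the crossing made by the final path $\beta_0$, if $i=0$. With $v$ ranging over the words of length $k$ in $u_0,u_1$, equations \eqref{eq: cyclic} and \eqref{eq: lambda2} give
\begin{align*}
\Xi(\{\rho_z\circ c_1\})&=\sum_{v\text{ ends in }u_0}\langle\lambda_2,vu_1\rangle=k,\\
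\Xi(\{\rho_z\circ c_0\})&=\sum_{v\text{ ends in }u_0}\langle\lambda_2,vu_0\rangle+\sum_{v}\langle\lambda_2,vu_0\rangle=0+1.\qedhere
\end{align*}
\end{proof}

We pass to dimension four by turning one parameter into a coordinate. Regard $S^{k+1}$ as the reduced suspension of $(S^k,b_0)$, and write $z=(t,b)$ with $t\in[0,1]$ and $b\in S^k$. Let $N^+=[0,1]\times M^+$ and $N=[0,1]\times M$, and set
\[
\varphi_{b,\sigma}(t,n)=(t,\rho_{(t,b),\sigma}(n)),\qquad \varphi_b=\varphi_{b,1}|_N .
\]
The manifold $N$ is a boundary connected sum of three copies of $S^2\times D^2$, a barbell with three cuffs. The diffeomorphisms $\varphi_b$ are the identity near $\partial N$, and $\varphi_{b_0}=\id$.

Next we embed $N$ in $X=S^2\times\Sigma$. Choose the metric on $\Sigma$ so that it contains a flat annulus
\[
A=[-1,1]\times\RR/\ZZ,
\]
whose core $\gamma$ is nonseparating. In higher genus, this is done by inserting a flat cylinder along a simple closed geodesic of a hyperbolic metric, smoothing with a convex warping function, and rescaling. Choose $\alpha$ with $\alpha(\gamma)=1$. Let $A_+$ and $A_-$ be the open subannuli where the first coordinate lies in $(0,1)$ and in $(-1,0)$. Fix a lift $\widetilde A=[-1,1]\times\RR\subset\tS$. It is convex, and its stabilizer is generated by $\gamma$, which acts as the unit translation.

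Let $O=(0,1)\times(0,\frac12)$, regarded as a subset of $A_+$ and also of $\widetilde A$. Take two small squares
\[
\Delta_i=\{(t_i+\varepsilon t,\ \tfrac14+\varepsilon r)\mid t,r\in[0,1]\}\subset O,\qquad i=0,1,
\]
whose projections to the first coordinate are disjoint. Define an embedding $j_0:N^+\to S^2\times O$ as follows. It identifies $[0,1]\times P_i$ with $S^2\times\Delta_i$ by means of the coordinates $(t,r)$. The rest of $N^+$ is a $1$-handle joining these two pieces, and we embed it in $\operatorname{int}(U)\times O$. Then $j_0(N^+)$ meets $s(\Sigma)$ exactly in the two disks $s(\Delta_i)=j_0([0,1]\times c_i)$. For $x\in\Delta_i$ with coordinates $(t,r)$, write $\hat x=(t,c_i(r))\in N$.

Fix $m\geq1$. We make the embedding of $N$ self-referential, in the sense of \cite{Gabai}, by a regular homotopy $j_\tau:N\to X$ which moves only the handle $[0,1]\times H_0$ and keeps it in $\operatorname{int}(U)\times A_+$. Make the middle of this handle thin. Pull it out, in the complement of the rest of $j_0(N)$, along an arc which goes $m$ times around $A_+$ in the negative direction and returns to the third cuff. Then pass it once through that cuff, across the disk $K=[0,1]\times c_2$. The map $j_\tau$ is an embedding before and after this crossing.

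We use the following model for the crossing. Near $j_0(K)$, take coordinates $(v,w)\in\RR^2\times\RR^2$ in which $j_0(N)$ is $\{w\in[0,1]^2\}$ and $j_0(K)$ is the part of it where $v=0$. Near $[0,1]\times L$, take coordinates $(l,\eta)\in[-1,2]\times D^3$ on the handle in which $[0,1]\times L=\{l=0\}$. During the crossing,
\[
j_\tau(l,\eta)=(\varepsilon\eta_1,\ \varepsilon\eta_2,\ l,\ \vartheta(\tau)+\varepsilon\eta_3),
\]
where $\vartheta$ increases from $-1$ to $2$. So a point $(v,w)$ of the cuff meets a point $(l,\eta)$ of the handle if and only if
\begin{equation}\label{eq: crossing}
v=\varepsilon(\eta_1,\eta_2),\qquad l=w_1,
\end{equation}
and they meet at exactly one time $\tau$.

Let $f_{m,b}$ be the diffeomorphism of $X$ which equals $j_1\varphi_bj_1^{-1}$ on $j_1(N)$ and the identity elsewhere. Since $N$ is simply connected, it has an equivariant lift $\tilde f_{m,b}$ supported in the preimage of $j_1(N)$. We obtain a based map
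\[
f_m:S^k\to\Diff(X)
\]
with support in $S^2\times A_+$. There is an admissible homotopy $e^m$ from $s$ to $\tilde f_{m,b}\circ s$. It is the lift of the homotopy which is constant outside $\Delta_0\cup\Delta_1$, and which on these squares is $j_0\varphi_{b,\sigma}(\hat x)$, $0\leq\sigma\leq1$, followed by $j_\tau\varphi_b(\hat x)$, $0\leq\tau\leq1$.

\begin{proposition}\label{prop: even}
Let $k$ be even. Then $\delta_m(e^m)$ is odd, and $\delta_n(e^m)=0$ for $n>m$.
\end{proposition}

\begin{proof}
The first half of $e^m$ is an isotopy, so all double points come from the crossing. Up to the action of $\Gamma$, the ordered pairs of distinct points with the same image are
\[
(x,\gamma^mx')\qquad\text{and}\qquad(x',\gamma^{-m}x),
\]
where $x,x'\in\Delta_0\cup\Delta_1$, and the point $\varphi_b(\hat x)$ of the cuff and the point $\varphi_b(\hat x')$ of the handle satisfy \eqref{eq: crossing}.

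Suppose that such a pair, together with some $g\in\Gamma$, defines a point of $W_n$. The segment joining the pair lies in $\widetilde A$, so $g$ stabilizes $\widetilde A$, and hence $g=\gamma^n$. The condition defining $W_n$ then says that the two points have the same first coordinate, and that the second coordinate increases by at least $n$ from one to the other. This never holds for pairs of the second kind, and it never holds if $n>m$. So $Z_n(e^m)$ is empty for $n>m$. For $n=m$, it says that $x$ and $x'$ lie in the same square $\Delta_i$ and have coordinates $(t,r)$ and $(t,r')$ with $r<r'$. Thus $Z_m(e^m)$ is the set of tuples $(i,z,r,r')$, with $z=(t,b)$ and $r<r'$, for which the points $(t,\rho_zc_i(r))$ and $(t,\rho_zc_i(r'))$ satisfy \eqref{eq: crossing}. Here and below, zero sets are understood to be perturbed into transverse position.

We identify the class $\ell^*\xi_k$ modulo $2$. We may compose all paths with $\kappa$. The double point lies over $U$, so the two paths which make up $\ell$ then become loops $\ell_x$ and $\ell_{x'}$ based at $q$. Restricting the homotopy to the segment $[x,x']$ gives a homotopy, continuous over $Z_m(e^m)$,
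\[
\ell_{x'}\simeq\ell_x\cdot\ell',\qquad\text{where }\ \ell'=h\circ\rho_z\circ c_i|_{[r,r']}.
\]
Hence $\ell\simeq\ell_x\cdot(\ell')^{-1}\cdot\ell_x^{-1}$. The Hopf algebra $H_*(\Omega S^2;\FF_2)=\FF_2[u]$ is commutative and its antipode is the identity. So conjugation and inversion act trivially on it, and $\ell^*\xi_k=(\ell')^*\xi_k$ modulo $2$.

Finally, multiply the right sides of \eqref{eq: crossing} by a parameter which decreases from $1$ to $0$. The two points stay in disjoint neighborhoods of $K$ and $[0,1]\times L$, away from the shells. So the solutions stay away from $r=r'$ and from $\partial\Delta_i$, and $\ell'$ remains a loop based at $q$. This gives a bordism, over $\Omega S^2$, from $Z_m(e^m)$ to the union of the manifolds \eqref{eq: Y} for the families $\rho_z\circ c_0$ and $\rho_z\circ c_1$. By Lemma \ref{lem: count}, $\delta_m(e^m)\equiv k+1\equiv1$ modulo $2$.
\end{proof}

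Now let $k$ be odd, and let $f_m$ and $e^m$ be the families constructed above for the even number $k-1$. For $\theta\in S^1=\RR/\ZZ$, let $R_\theta$ denote the rotation of $A$ by $\theta$, and also the induced rotation of $S^2\times A$. The commutator
\[
(\theta,b)\mapsto R_\theta f_{m,b}R_\theta^{-1}\circ f_{m,b}^{-1}
\]
is the identity on $S^1\vee S^{k-1}$. It therefore defines a based map $F_m:S^k\to\Diff(X)$ with support in $S^2\times A$. Slide the support of the last factor from $A_+$ to $A_-$ by translation, and call the resulting family $F'_m:S^1\times S^{k-1}\to\Diff(X)$. The collapse map $S^1\times S^{k-1}\to S^k$ has degree one and its domain bounds, so it is bordant to the identity of $S^k$. Thus $F'_m$ is bordant to $F_m$ through diffeomorphisms supported in $S^2\times A$.

\begin{proposition}\label{prop: odd}
Let $k$ be odd. There is an admissible homotopy $E^m$ from $s$ to the image of $s$ under an equivariant lift of $F'_m$, such that $\delta_m(E^m)$ is odd and $\delta_n(E^m)=0$ for $n>m$.
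\end{proposition}

\begin{proof}
Over $A_+$, let $E^m$ be $R_\theta e^m_{b,\tau}R_\theta^{-1}$. This is periodic in $\theta$, because $e^m$ commutes with $\gamma$. Over $A_-$, let $E^m$ be the translate $\bar e^m$ of the homotopy which is defined like $e^m$, with $\varphi^{-1}$ in place of $\varphi$. Elsewhere let it equal $s$.

Each lift of $A_\pm$ is mapped into the part of $\tX$ above it. So the two points of any double point lie in a single lift of $A_+$ or of $A_-$. Since $R_\theta$ lifts to an isometry of $\widetilde A$ which commutes with $\gamma$, we get
\[
Z_n(E^m)\cong\bigl(S^1\times Z_n(e^m)\bigr)\sqcup\bigl(S^1\times Z_n(\bar e^m)\bigr).
\]
On the second piece, $\mathrm x$ and $\ell$ factor through the $(k-1)$-manifold $Z_n(\bar e^m)$, so this piece contributes zero. On the first piece, $\ell$ is independent of $\theta$, while $\mathrm x$ is the image under $R_\theta$ of a point of the contractible set $O$. Hence $\mathrm x^*\alpha$ is the generator of $H^1(S^1)$. It follows that $\delta_n(E^m)=\pm\delta_n(e^m)$, and Proposition \ref{prop: even} applies.
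\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
Choose an $\omega$-tame $J$, and use the bundle structure $X\to\Sigma=\Sigma_J$ of Theorem \ref{thm: ruling}. Choose the metric, the annulus $A$ and the class $\alpha$ as above.

Suppose first that the bundle is trivial, and identify $X$ with $S^2\times\Sigma$. Let $\delta$ be the invariant of Proposition \ref{prop: invariant}. Consider the spheres $f_m$ if $k$ is even and $F_m$ if $k$ is odd. By Corollary \ref{cor: compute} and Propositions \ref{prop: even} and \ref{prop: odd}, the value of $\delta$ on the $m$-th sphere has nonzero $m$-th coordinate, and all its later coordinates vanish. So these values are linearly independent.

If the bundle is nontrivial, we pass to a double cover, as in \cite{LW}. Trivialize the bundle over $A$, so that $f_m$, $F_m$ and $F'_m$ act on $X$. Let $\Sigma'\to\Sigma$ be the double cover corresponding to $\Gamma'=\alpha^{-1}(2\ZZ)$, and let $X'\to\Sigma'$ be the pulled-back bundle, which is trivial. The preimage $A'$ of $A$ is an annulus, and the integral class $\alpha/2$ on $\Sigma'$ takes the value $1$ on its core. Hence every map $A'\to\Diff^+(S^2)\simeq SO(3)$ extends over $\Sigma'$. So the pulled-back trivialization over $A'$ extends to an identification $X'\cong S^2\times\Sigma'$.

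Define $\delta$ for a family of forms on $X$ by pulling the family back to $X'$ and applying Proposition \ref{prop: invariant} there, with the pulled-back metric and the pulled-back class $\alpha$. On the universal cover $S^2\times\tS$, our diffeomorphisms are the same as in the product case. So we can compute $\delta$ from the same homotopies $e^m$ and $E^m$, now regarded as $\Gamma'$-equivariant. If $n$ is even, every $g$ with $\alpha(g)=n$ lies in $\Gamma'$. The new manifold $Z_n$ is then a double cover of the old one, and $\delta_n$ is multiplied by $2$. Thus the values of $\delta$ on the spheres with even $m$ are linearly independent.

For $k\geq1$ this proves the theorem, since a subgroup of $\ZZ^\infty$ of infinite rank is isomorphic to $\ZZ^\infty$. For $k=0$, let $b$ be the point of $S^0$ other than $b_0$. It remains to check that $(f_{m,b})_*\omega$ lies in $\cS_a$. On $S^2\times\Sigma$ or on $X'$, the diffeomorphism fixes a fiber and preserves the homotopy class of a section, so it acts trivially on the second homology. Since $H^2(X;\RR)$ injects into $H^2(X';\RR)$, the class $a$ is preserved in both cases.
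\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: main}]
(1) Rational stable homotopy agrees with rational homology. So if a sphere in $\cS$ is zero in rational homology, then a nonzero multiple of it bounds an oriented manifold in $\cS$, and $\delta$ vanishes on it. The spheres in the proof above are therefore linearly independent in $H_k(\cS;\QQ)$. They lie in the component of $\omega$ in $\cS_a$, and $\omega$ is arbitrary.

(2) A component of $\mathcal N$ is a component of the space of sections of a bundle over $X$ whose fiber is homotopy equivalent to $S^2$. So $\pi_k(\mathcal N,\omega)$ has a finite filtration whose quotients are subquotients of the groups $H^i(X;\pi_{i+k}(S^2))$, and all its subgroups are finitely generated. If $G$ is the kernel in question, then $\delta(\pi_k(\cS_a,\omega))/\delta(G)$ is finitely generated. Hence $\delta(G)$ has infinite rank.

(3) The composition in Theorem \ref{thm: main} vanishes on the image of $\pi_k(\Symp(X,\omega))$.
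\end{proof}

\section{Essential spheres on blow-ups}\label{sec: blowup}

Let $(X,\omega)$ be as in Theorem \ref{thm: blowup}, let $\Gamma=\pi_1(X)$, and fix $k\geq1$. The role of the ruling is now played by a symplectic $(-1)$-sphere $E$ of least area. We use a result of Pinsonnault \cite[Lemma 1.2]{Pinsonnault}: on a closed symplectic $4$-manifold other than $\mathbb{CP}^2\#\CPb$, an exceptional class of least area is represented by an embedded $J$-holomorphic sphere for every tame $J$.

\begin{lemma}\label{lem: E}
Let $f:S^k\to\Diff(X)$ be a based map such that $b\mapsto f_{b*}\omega$ is null-homotopic in $\cS_a$. Then $b\mapsto f_b|_E$ is homotopic, as a based sphere in $\Map(E,X)$, to a family of maps with image in $E$.
\end{lemma}

\begin{proof}
Choose a tame $J$ for which $E$ is holomorphic. Extend $f_{b*}J$ to a family $J_b$, $b\in D^{k+1}$, tamed by the forms of the null-homotopy. By Moser's theorem, $[E]$ is an exceptional class of least area for each of these forms. Its $J_b$-holomorphic representative is unique by positivity of intersections, and it is automatically regular. So these spheres form a bundle over $D^{k+1}$. Parametrize them by embeddings $\iota_b:E\to X$, with $\iota_{b_0}$ the inclusion. For $b\in S^k$ we have $f_b|_E=\iota_b\circ\psi_b$ with $\psi_b\in\Diff(E)$. Now contract $\iota$.
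\end{proof}

Since $X$ is not rational, all its minimal models have the same second Betti number \cite{McDuffRuled,McDuffImmersed}. So the blow-down of $E$ is not minimal, and there is a $(-1)$-sphere disjoint from $E$. Write $X=Y\#\CPb$ accordingly, with $E\subset Y$ and with the sum formed at a small ball $D\subset Y\setminus E$. We will move this summand around $Y$. For $k=1$, the resulting loops are closely related to those studied in \cite{Smirnov,Lin}.

Fix lifts $\widetilde E$ and $\widetilde D$ to the universal cover $\widetilde Y$. For $g\in\Gamma$, let $Y_g$ be the connected sum of $\widetilde Y$ with one copy of $\CPb$, formed at $g\widetilde D$. Collapsing the other summands gives a map $\tX\to Y_g$. If a based sphere $f$ in $\Diff(X)$ lifts to a based sphere $\tilde f$ in $\Diff(\tX)$, let
\[
\epsilon_g(f)\in\pi_k(\Map(\widetilde E,Y_g))
\]
be the class of the composition of $\tilde f_b|_{\widetilde E}$ with this map. Then $\epsilon_g$ is a homomorphism on the subgroup of $\pi_k(\Diff(X))$ formed by such spheres.

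Let $\mu\in\pi_{k+1}(\widetilde Y)$ be a class together with a lift to the frame bundle. Moving $D$ along $\mu$ and extending the isotopy gives diffeomorphisms $f_{b,\sigma}$ of $Y$, for $b\in S^k$ and $\sigma\in[0,1]$. They equal the identity if $\sigma=0$ or $b=b_0$, and $f_{b,1}$ is the identity near $D$. So $f_{b,1}$ defines a sphere $f^\mu$ in $\Diff(X)$, which lifts. The lifted homotopy $\tilde f_{b,\sigma}|_{\widetilde E}$ has compact image in $\widetilde Y$, so it meets only finitely many lifts of $D$. Hence
\begin{equation}\label{eq: finite}
\epsilon_g(f^\mu)=0\quad\text{for all but finitely many }g\in\Gamma.
\end{equation}

\begin{lemma}\label{lem: push}
For every $g\in\Gamma$ there is a class $\mu$ such that no nonzero multiple of $\epsilon_g(f^\mu)$ is represented by maps with image in $\widetilde E$.
\end{lemma}

\begin{proof}
Choose distinct elements $g_1,\dots,g_k\in\Gamma$ with $g_1=g^{-1}$. After applying the deck transformation $g_1$, the statement concerns the motion of the sphere $g_1\widetilde E$ in $Y_1$, the manifold indexed by the identity of $\Gamma$.

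Let $V\subset\widetilde Y$ be a boundary connected sum of a ball around $\widetilde D$ with tubular neighborhoods of the spheres $g_i\widetilde E$. Then $\partial V\cong S^3$. Let $V'=V\#\CPb\subset Y_1$. It is homotopy equivalent to a wedge of $2$-spheres $y_0,y_1,\dots,y_k$, where $y_0$ is the new exceptional sphere and $y_i=g_i\widetilde E$. The complement of $V'$ is connected and noncompact. The Pontryagin--Thom construction on a proper ray starting at $\partial V$ maps this complement to $\partial V$, with degree one on the boundary. So $Y_1$ retracts onto $V'$.

Let $\mu$ be a nonzero multiple of the Whitehead product $[y_1,[y_2,\dots,y_k]]\in\pi_{k+1}(V)$ which lifts to the frame bundle. Such a multiple exists: the obstruction lies in $\pi_k(SO(4))$, which is finite for $k\neq3$, and for $k=3$ it vanishes because $H^4(V)=0$. Let $\Psi_{b,\sigma}$ be an isotopy supported in the interior of $V$ which moves $\widetilde D$ in the same way as $\tilde f_{b,\sigma}$. Then $\Psi_{b,\sigma}^{-1}\tilde f_{b,\sigma}$ fixes $\widetilde D$ for all $\sigma$. So $\tilde f_{b,1}$ and $\Psi_{b,1}$ define homotopic spheres of diffeomorphisms of $Y_1$, and we may compute with $\Psi_{b,1}$ acting on $V'$.

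Take a base point on $\partial V$. The sphere $\Psi_{b,1}$ induces a graded derivation $\partial$ of degree $k$ on the free algebra $H_*(\Omega V';\QQ)=\QQ\langle y_0,\dots,y_k\rangle$. The boundary sphere represents $\pm\sum_i y_i^2$ and is fixed pointwise, so
\begin{equation}\label{eq: derivation}
\partial(y_0^2)+\sum_{i=1}^k\bigl(\partial(y_i)\,y_i+(-1)^ky_i\,\partial(y_i)\bigr)=0 .
\end{equation}
As in the proof of Lemma \ref{lem: count}, $\partial(y_0)$ is the graded commutator $[\lambda,y_0]$, where $\lambda$ agrees with the Hurewicz image of $\pm\mu$ up to words containing $y_0$. Hence $\partial(y_0^2)=\lambda y_0^2-y_0^2\lambda$, and this contains the word $y_1y_2\cdots y_ky_0^2$ with nonzero coefficient. The only other term of \eqref{eq: derivation} that can contain this word is $y_1\partial(y_1)$. So $\partial(y_1)$ contains the word $y_2\cdots y_ky_0^2$.

Let $Q$ be the wedge of the spheres $y_i$ with $i\neq1$. Map $Y_1$ to $Q$ by retracting onto $V'$ and collapsing $y_1$. The family $\Psi_{b,1}\circ y_1$ becomes an element of $\pi_k(\Omega^2Q)=\pi_{k+1}(\Omega Q)$ whose rational Hurewicz image is nonzero. The group $\pi_k(\Omega^2Q)$ injects into $\pi_k(\Map(S^2,Q))$, based at the constant map, so the family has infinite order there. On the other hand, every family with image in $g_1\widetilde E$ becomes constant.
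\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: blowup}]
We choose elements $h_n\in\Gamma$ and classes $\mu_n$ inductively. Since $\Gamma$ is infinite, \eqref{eq: finite} allows us to pick $h_n$ with $\epsilon_{h_n}(f^{\mu_j})=0$ for all $j<n$. Let $\mu_n$ be the class given by Lemma \ref{lem: push} for $g=h_n$. Consider a combination $f=\sum_{j\leq n}d_jf^{\mu_j}$ in the abelian group $\pi_k(\Diff(X))$, with $d_n\neq0$. Then $\epsilon_{h_n}(f)=d_n\epsilon_{h_n}(f^{\mu_n})$ is not represented by maps into $\widetilde E$. By Lemma \ref{lem: E}, the image of $f$ in $\pi_k(\cS_a,\omega)$ is nontrivial. So the images of the spheres $f^{\mu_n}$ generate a subgroup isomorphic to $\ZZ^\infty$.
\end{proof}

\end{document}
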